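\documentclass[letterpaper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\begin{document}

\title[Nonlinear spectral gaps of warped cones]{Nonlinear spectral gaps of warped cones and expanders for random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geometric expander, that is, every expander obtained by discretizing an expanding Lipschitz action on a closed manifold, is an expander with respect to random regular graphs. This answers a question of Fisher, Nguyen and van Limbeek, and it applies to the original expanders of Margulis. We also prove a rigidity theorem for warped cones over translation actions: if the target group is free, then maps of small average energy are close to affine maps. This gives infinitely many explicit expanders, each of which is an expander with respect to all the others. The proofs compare a map with its small displacements along the manifold.
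\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brief overview}
The results below can be read as statements about graphs or about group actions. Fisher, Nguyen and van Limbeek \cite{FNL} showed that actions on manifolds produce continua of expanders that are pairwise not quasi-isometric. They pointed out that applications in computer science need a stronger property, expansion with respect to random graphs, and they left open whether geometric expanders have it \cite[\S1.3]{FNL}. We show that all of them do. The action need not be isometric, free or volume preserving. This is described in Subsection \ref{sec:intro-exp}.

On the side of actions, the rigidity theorem of \cite{FNL} obtains an affine map from a quasi-isometry of warped cones. For translation actions with spectral gap and a free target group, we obtain one from a much weaker input, a map whose edges are short on average. This is described in Subsection \ref{sec:intro-cones}.

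\subsection{Expanders}\label{sec:intro-exp}
Let $X=(V,E)$ be a finite graph, $(Y,\rho)$ a metric space and $p\ge1$. Write $\gamma(X,\rho^p)$ for the least constant $\gamma$ such that every $F:V\to Y$ satisfies
\[
\frac1{|V|^2}\sum_{u,v\in V}\rho(F(u),F(v))^p\le\frac{\gamma}{|E|}\sum_{\{u,v\}\in E}\rho(F(u),F(v))^p .
\]
A growing sequence of graphs of bounded degree is an \emph{expander with respect to} a class of metric spaces if $\gamma$ is bounded uniformly over the sequence and the class. For Hilbert space and $p=2$ this is the usual notion.

Throughout, $M$ is a closed Riemannian manifold of positive dimension with normalized volume $\mu$. The group $\Gamma$ has a finite symmetric generating set $S$ and acts on $M$ by bi-Lipschitz homeomorphisms.

\begin{dfn}\label{dfn:geom}
The action is \emph{expanding} if there is $C_0$ such that
\begin{equation}\label{eq:expand}
2\mu(A)(1-\mu(A))\le C_0\sum_{s\in S}\mu(A\mathbin{\triangle}s^{-1}A)
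\end{equation}
for every measurable $A\subseteq M$. A \emph{geometric expander} is a sequence of graphs $X_n$ of bounded degree, with $|X_n|\to\infty$, that arises from an expanding action as follows.
\begin{itemize}
\item The vertices of $X_n$ are the cells of a measurable partition of $M$, and their volumes are uniformly comparable to $1/|X_n|$.
\item Distinct cells $A,B$ are adjacent if $\mu(sA\cap B)>0$ for some $s\in S$. Further edges are allowed.
\end{itemize}
\end{dfn}

This is Vigolo's construction \cite{Vig}. For volume preserving actions, \eqref{eq:expand} is equivalent to a spectral gap. The standard example is the graph $X_t(\Gamma)$ built on the Voronoi cells of a maximal $1/t$-separated set. Here $x$ and $y$ are joined if $sB(x,2/t)$ meets $B(y,2/t)$ for some $s\in S\cup\{1\}$. These graphs discretize the level sets of Roe's warped cone \cite{Roe}. They include the expanders and superexpanders of \cite{FNL,dLV} and the origami expanders of \cite{AKLS}. The action of $\SL(2,\Z)$ on the torus, cut into squares, gives the Gabber--Galil graphs \cite{GG}. These are uniformly bi-Lipschitz to the graphs of Margulis \cite{Mar}.

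\begin{thm}\label{thm:random}
For every geometric expander $\{X_n\}$ there is a constant $C$ with the following property. Fix $\Delta\ge3$ and let $H$ be a uniformly random $\Delta$-regular graph on $N$ vertices, with path metric $d_H$. With probability tending to $1$ as $N\to\infty$,
\[
\gamma(X_n,d_H^{\,p})\le (Cp)^p\qquad\text{for all $n$ and all $p\ge1$.}
\]
\end{thm}

For example, take any $n^2$ vertices of a typical regular graph and index them by $(\Z/n)^2$. Their average distance can be estimated, within a universal factor, from the $O(n^2)$ distances along the edges of Margulis's graph.

Theorem \ref{thm:random} comes from a deterministic statement about the action. For a bounded measurable map $f$ from $M$ to a separable metric space $(Y,\rho)$, define its \emph{variation} and \emph{energy} by
\[
\Var(f)=\iint\rho(f(x),f(y))\,d\mu(x)\,d\mu(y),\qquad
\E(f)=\sum_{s\in S}\int\rho(f(sx),f(x))\,d\mu(x).
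\]
A \emph{metric graph} is a finite connected graph with positive edge lengths. Maps into a metric graph always take values in its vertex set.

\begin{thm}\label{thm:girth}
For every expanding action there is a constant $C$ such that $\Var(f)\le C\,\E(f)$ for all measurable $f:M\to(H,\min\{d_H,R\})$, whenever $R>0$ and
\begin{enumerate}[(i)]
\item $H$ is a metric graph with no cycle shorter than $R$, or
\item $H$ is a finite connected graph in which every ball of radius $R$ spans at most one cycle.
\end{enumerate}
\end{thm}

There is no condition on the degrees of $H$. In particular, geometric expanders are expanders with respect to every family of graphs whose girth is comparable to the diameter. Our proof of Theorem \ref{thm:girth} does not give a value for $C$. For translation actions we obtain the best constant up to a universal factor, since two-point targets force $C$ to be at least the best constant in \eqref{eq:expand}.

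\begin{thm}\label{thm:translation}
If $M$ is a compact connected Lie group with Haar measure and $\Gamma$ acts by left translations, then Theorem \ref{thm:girth}(i) holds with $C=200\,C_0$.
\end{thm}

The next consequence fails for expanders whose girth is comparable to their diameter, by examples of Gromov and Kondo \cite{Gro,Kon}.

\begin{cor}\label{cor:cat0}
Every geometric expander is an expander, with $p=2$, with respect to the class of all complete, locally finite, piecewise Euclidean $\mathrm{CAT}(0)$ complexes of dimension two.
\end{cor}

\subsection{Warped cones}\label{sec:intro-cones}
We now let the target be a warped cone. Let $L=\SU(\ell)$, with the operator norm $\|\cdot\|$. Let $\Lambda<L$ be a nontrivial free group of finite rank, with word length $|\cdot|$ in a free basis. For $t\ge1$, the level set $L_t$ of the warped cone is $L$ with the metric
\[
\rho_t(y,y')=\min_{\lambda\in\Lambda}\big(|\lambda|+t\|\lambda y-y'\|\big).
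\]
The role of the girth is played by
\[
g_t=\min_{\lambda\ne1}\big(|\lambda|+t\|\lambda-1\|\big),
\]
which tends to infinity with $t$. A map from a compact group $K$ to $L$ is \emph{affine} if it has the form $x\mapsto\delta(x)y$, where $y\in L$ and $\delta$ is a continuous, possibly trivial, homomorphism.

\begin{thm}\label{thm:rigid}
Let $K$ be a compact simply connected Lie group, and let $\Gamma<K$ be a finitely generated subgroup acting on $K$ with spectral gap. There is $C$ such that for every $t\ge1$ and every measurable $f:K\to L_t$ with $\E(f)\le g_t/C$, some affine map $f_0$ satisfies
\[
\int_K\rho_t(f(x),f_0(x))\,d\mu(x)\le C\,\E(f).
\]
\end{thm}

For groups with algebraic entries this decides when one warped cone is an expander with respect to another.

\begin{cor}\label{cor:mutual}
Let $\Gamma<\SU(k)$ and $\Lambda<\SU(\ell)$, with $k,\ell\ge2$, be finitely generated dense subgroups with algebraic entries. Assume that $\Lambda$ is free, and let $p\ge1$. Exactly one of the following holds.
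\begin{enumerate}[(a)]
\item A nontrivial continuous homomorphism $\SU(k)\to\SU(\ell)$ maps $\Gamma$ into $\Lambda$.
\item $\{X_t(\Gamma)\}_t$ is an expander with respect to the class of graphs $\{X_t(\Lambda)\}_t$.
\end{enumerate}
In particular, the Lubotzky--Phillips--Sarnak subgroups of $\SU(2)$ attached to the primes $q\equiv1\pmod 4$ give infinitely many expanders, each of which is an expander with respect to every other.
\end{cor}

\subsection{History and motivations}
The first expander with respect to random regular graphs was constructed by Mendel and Naor \cite{MN}, for $p=2$. It is a special sequence built by iterated zig-zag products and analyzed with martingales in Euclidean cones. Eskenazis, Mendel and Naor \cite{EMN} extended this construction to all exponents. Altschuler, Dodos, Tikhomirov and Tyros \cite{ADTT1} proved that random regular graphs also have the property, which solved a problem of Kleinberg. Their proof uses that neighborhoods in the domain grow at the rate of the regular tree, and Altschuler \cite{Alt} has shown that Ramanujan graphs grow at this rate. The graphs $X_t(\Gamma)$ have short cycles everywhere, and neither method applies to them.

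Several ideas used below come from elsewhere. Deforming a map by right translations and then applying a spectral gap is a technique of orbit equivalence theory, which goes back to Popa and Furman and was developed by Ioana \cite{Io1}. The closest result in spirit is Ioana's theorem that translation actions with spectral gap on connected groups are not orbit equivalent to profinite actions \cite{Io2}. The positivity of the kernel $e^{-d}$ on trees is due to Haagerup \cite{Haa}. The limit taken in Section \ref{sec:limit} is a variant of a semiclassical measure \cite{Ger}. The passage from $p=1$ to all $p$ is Matou\v{s}ek's extrapolation argument \cite{Mat}; for metric targets see \cite{ADTT2}.

\subsection{Hypotheses on group actions}
Theorem \ref{thm:random} is false for general expanders. Consider all cubic graphs on $N$ vertices whose nontrivial normalized eigenvalues have modulus at most $0.99$. Almost all cubic graphs qualify \cite{Fri}. Their tensor product has the same eigenvalue bound. Its zig-zag product $G_N$ with an expander of fixed degree has bounded degree and a uniform spectral gap \cite{RVW}. The graph $G_N$ projects to each factor $H$, taking edges to edges and the uniform measure to the uniform measure. So $\gamma(G_N,d_H)\ge c\log N$ for almost all $H$.

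Likewise, the manifold in Theorem \ref{thm:girth} cannot be replaced by a Cantor set. A free profinite action of a free group factors onto graphs of arbitrarily large girth, and it may have a spectral gap. In Theorem \ref{thm:rigid} we use that the Cayley graph of $\Lambda$ is a tree, and we do not treat other target groups.

\subsection{Basic intuition and outline of the proofs and the paper}
Let $f:K\to H$ have small energy and large variation, where $K$ is a connected compact group. The translates $f(\,\cdot\,k)$ have the same energy as $f$. By connectedness, one of them lies at an average distance from $f$ that is much larger than the energy and much smaller than the variation. The geodesic from $f(x)$ to $f(xk)$ is then long, and only its ends change when $x$ is replaced by $sx$. Its indicator function is an almost invariant map to $L^1(H)$, so it is almost constant. Hence all these geodesics lie in one place, and the variation of $f$ was small after all. After the preliminaries of Section \ref{sec:prelim}, this argument is given in Section \ref{sec:translation}.

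A general action has no commuting translations, and it distorts small balls. We replace the translation by an average over a small neighborhood whose shape is read off from $f$. Section \ref{sec:graphs} proves the estimates on graphs needed for averaged geodesics. In Section \ref{sec:limit} we take a sequence of counterexamples and rescale at the scale where they begin to vary. The limit is a positive definite function on almost every tangent space, invariant under the derivative of the action. In Section \ref{sec:averages} its level sets supply the neighborhoods, and we prove Theorem \ref{thm:girth}.

When the target is a warped cone, the same reasoning shows that $f(xk)$ can move away from $f(x)$ only in the manifold direction. In Section \ref{sec:rigid} we integrate this motion to a homomorphism. Section \ref{sec:families} deduces the statements about expanders.

\section{Preliminary remarks}\label{sec:prelim}

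\subsection{Generalities for expanding actions}
Fix an expanding action, and let $J\ge1$ bound the densities of the measures $s_*\mu$ for $s\in S$. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on the actions under discussion. By \eqref{eq:expand}, invariant measurable functions are constant almost everywhere. For $p\ge1$ put
\[
\Var_p(f)=\|\rho(f(x),f(y))\|_{L^p(\mu\times\mu)},\qquad
\E_p(f)=\sum_{s\in S}\|\rho(f(sx),f(x))\|_{L^p(\mu)}.
\]

\begin{lem}\label{lem:basic}
Let $f:M\to Y$ be bounded and measurable.
\begin{enumerate}[(a)]
\item If $Y$ is $\R$, an $L^1$-space or a Hilbert space, then $\Var(f)\le C_0\E(f)$.
\item If $\mu\{\rho(f,a)\le r\}\ge c>0$ for some $a\in Y$, then $\Var(f)\le2r+C_0\E(f)/c$.
\item For every $p\ge1$, we have $\Var_p(f)\le4\Var(f)+4JC_0\,p\,\E_p(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
For indicator functions (a) is \eqref{eq:expand}. Integration over level sets gives the real case, and Fubini's theorem gives the case of $L^1$. A Hilbert space embeds isometrically in $L^1$.

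For (b), let $u=(\rho(f,a)-r)_+$. It vanishes on a set of measure at least $c$, so $2c\int u\le\Var(u)\le C_0\E(f)$. Also $\Var(f)\le2r+2\int u$.

For (c), choose $a$ with $\int\rho(f,a)\le\Var(f)$, and define $u$ as above with $r=2\Var(f)$. Then $u$ vanishes on half of $M$. By (a) and H\"older's inequality,
\[
\|u\|_p^p\le\Var(u^p)\le C_0\,p\sum_{s\in S}\|u\circ s-u\|_p\big(\|u\circ s\|_p^{p-1}+\|u\|_p^{p-1}\big).
\]
Hence $\|u\|_p\le2JC_0\,p\,\E_p(f)$. Finally $\Var_p(f)\le2r+2\|u\|_p$.
\end{proof}

\subsection{Technical cutoff lemma}
Give $Y\times Y$ the metric $\rho(a,a')+\rho(b,b')$. Fix $B,D>0$, and let $I$ be a map from $\{(a,b):\rho(a,b)\le3D\}$ to an $L^1$-space. We call $I$ \emph{$B$-controlled} if it is $B$-Lipschitz and $\|I\|\le3BD$. We call it \emph{local} if $I(a,b)$ and $I(a',b')$ have disjoint supports whenever $\rho(a,a')>8D$. Let $\chi$ equal $1$ on $[0,2D]$, vanish on $[3D,\infty)$, and be affine in between.

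\begin{lem}\label{lem:cutoff}
Let $f_1,f_2:M\to Y$ have energy at most $\sigma$, and let $I$ be $B$-controlled. Put $u=\rho(f_1,f_2)$ and $F=\chi(u)\,I(f_1,f_2)$, with $F=0$ where $u>3D$. Then
\[
\int\Big|u-\int u\Big|\le2C_0\sigma\qquad\text{and}\qquad\Var(F)\le8BC_0\sigma .
\]
If moreover $I$ is local and $\Var(f_1)>16D+2C_0\sigma$, then $\int\|F\|\le8BC_0\sigma$.
\end{lem}

\begin{proof}
The function $\rho$ is $1$-Lipschitz on $Y\times Y$. Since $\chi$ is $1/D$-Lipschitz, the map $\chi(\rho)I$, extended by zero, is $4B$-Lipschitz. So the first two bounds follow from Lemma \ref{lem:basic}(a).

Under the further hypotheses, Lemma \ref{lem:basic}(b) shows that for every $x$, the set of $y$ with $\rho(f_1(x),f_1(y))>8D$ has measure at least $1/2$. For such pairs $\|F(x)-F(y)\|=\|F(x)\|+\|F(y)\|$. Hence $\int\|F\|\le\Var(F)$.
\end{proof}

\section{Translation actions}\label{sec:translation}

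We will often use the following fact. In a tree, the symmetric difference of two geodesics $[a,b]$ and $[a',b']$ is contained in $[a,a']\cup[b,b']$. The same holds in a metric graph if the four geodesics have total length less than the girth, because their union is then a tree.

\begin{proof}[Proof of Theorem \ref{thm:translation}]
Write $K=M$, $\rho=\min\{d_H,R\}$ and $\sigma=\E(f)$. If $\sigma=0$, then $f$ is constant. Suppose that $\Var(f)>200\,C_0\sigma>0$, and put $D=11\,C_0\sigma$. Then $R\ge\Var(f)>12D$.

The function $k\mapsto\int\rho(f(x),f(xk))\,d\mu(x)$ is continuous, vanishes at the identity, and has mean $\Var(f)>D$. As $K$ is connected, it equals $D$ at some $k$. Put $f_1=f$ and $f_2=f(\,\cdot\,k)$. Both have energy $\sigma$.

For $\rho(a,b)\le3D$, let $I(a,b)\in L^1(H)$ be the indicator function of the geodesic $[a,b]$. Then $\|I\|\le3D$ and $I$ is local. Take two pairs at distance $\eps$. If $\eps\le6D$, the four geodesics have total length at most $12D$, so $\|I(a,b)-I(a',b')\|\le\eps$. If $\eps>6D$, the same bound is trivial. Thus $I$ is $1$-controlled.

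We have $\Var(f)>16D+2C_0\sigma$, so Lemma \ref{lem:cutoff} gives $\int\|F\|\le8C_0\sigma$. On the other hand $\|F\|=\chi(u)u\ge D-|u-D|$ and $\int u=D$. Hence $\int\|F\|\ge D-2C_0\sigma=9C_0\sigma$, a contradiction.
\end{proof}

\section{Averages of geodesics in graphs of large girth}\label{sec:graphs}

\subsection{Setup}
Let $(H,d)$ be a metric graph with no cycle shorter than $g$. Choose a geodesic $[a,b]$ for each pair of vertices and set
\[
w(a,b)=e^{-d(a,b)}\big(1,\one_{[a,b]}\big)\in\R\oplus L^2(H).
\]
Since $1+d\le e^d$, we have $\|w(a,b)\|\le e^{-d(a,b)/2}$. Let $\nu$ be a signed measure on the vertices, with total variation $\|\nu\|$. Define
\[
W(a,\nu)=\big(\alpha(a,\nu),\Phi(a,\nu)\big)=\int w(a,b)\,d\nu(b),\qquad
Q(\nu)=\iint e^{-d(b,b')}\,d\nu(b)\,d\nu(b').
\]
For positive $\nu$, the number $\alpha$ measures the mass of $\nu$ near $a$, and $\Phi$ is a weighted average of geodesics starting at $a$.

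\begin{lem}\label{lem:w}\mbox{}
\begin{enumerate}[(a)]
\item If $\eps=d(a,a')+d(b,b')$, then $\|w(a,b)-w(a',b')\|\le3\sqrt\eps+6e^{-g/4}$.
\item If $\nu,\nu'$ are probability measures, then $0\le\langle\Phi(a,\nu),\Phi(a',\nu')\rangle\le e^{-d(a,a')/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) we may assume $\eps\le1$. If $d(a,b)<g/2-1$, then $[a,b]\mathbin{\triangle}[a',b']$ has length at most $\eps$. The difference then has norm at most $\sqrt\eps+(e^\eps-1)\le3\sqrt\eps$. Otherwise both vectors have norm at most $e^{1-g/4}$.

For (b), suppose that $[a,b]$ meets $[a',b']$. Then $\tau=d(a,b)+d(a',b')$ is at least $d(a,a')$, and the pair $(b,b')$ contributes at most $\tau e^{-\tau}\le e^{-\tau/2}$.
\end{proof}

\subsection{Approximate positivity}
The kernel $e^{-d}$ need not be positive definite on $H$. It is nearly so on any bounded number of points, and this is enough for us.

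\begin{lem}\label{lem:positive}
Let $q\ge2$ be an integer with $q^3<g$. For every vertex $a$ and every signed measure $\nu$,
\[
\|W(a,\nu)\|^2\le Q(\nu)+\frac{3\|\nu\|^2}{q-1}.
\]
\end{lem}

\begin{proof}
Put $T(b,b')=e^{-d(b,b')}-\langle w(a,b),w(a,b')\rangle$. Suppose first that $H$ is a tree, and let $\tau(b,b')=\langle\one_{[a,b]},\one_{[a,b']}\rangle$. Then $d(b,b')=d(a,b)+d(a,b')-2\tau(b,b')$, so
\[
T(b,b')=e^{-d(a,b)}e^{-d(a,b')}\big(e^{2\tau(b,b')}-1-\tau(b,b')\big).
\]
The kernel $\tau$ is positive semidefinite, and $e^{2\tau}-1-\tau$ is a power series in $\tau$ with nonnegative coefficients. By Schur's product theorem $T$ is positive semidefinite, and so is $e^{-d}$. It follows that $T$ is positive semidefinite on a forest, where we put $d=\infty$ and $w=0$ between different components.

Now take vertices $b_1,\dots,b_q$ of a general $H$. Let $F$ consist of $a,b_1,\dots,b_q$ and the geodesics joining those pairs of them that are at distance at most $q$. Its length is at most $q^3$, so it is a forest. For each pair of these points, the distances in $F$ and in $H$ are either equal or both larger than $q$. So on the points $b_i$, the kernels $T$ of $F$ and of $H$ differ by at most $e^{-q}+e^{-q/2}\le2/q$. Hence, for all signs $\epsilon_i$,
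\[
\sum_{i,j}\epsilon_i\epsilon_jT(b_i,b_j)\ge-2q .
\]
Choose the $b_i$ independently with law $|\nu|/\|\nu\|$, and let $\epsilon_i$ be the sign of $\nu$ at $b_i$. Taking expectations and using $T(b,b)\le1$, we get $q(q-1)\iint T\,d\nu\,d\nu\ge-3q\|\nu\|^2$.
\end{proof}

\subsection{Uniqueness of the center}
A measure that is concentrated near $a$ and has $\Phi(a,\nu)=0$ determines $a$. We need a stable form of this.

\begin{lem}\label{lem:center}
Let $g>10$, and let $\nu\ge0$ have mass at most $1$. If $\alpha(a,\nu)$ and $\alpha(a',\nu)$ are both at least $0.7$, then
\[
d(a,a')\le9\big(\|\Phi(a,\nu)\|+\|\Phi(a',\nu)\|\big)^2 .
\]
\end{lem}

\begin{proof}
Put $\theta(b)=\min\{e^{-d(a,b)},e^{-d(a',b)}\}$. Then
\[
e^{-d(a,b)}+e^{-d(a',b)}-1\le\theta(b)\le e^{-d(a,a')/2}.
\]
So $\int\theta\,d\nu\ge0.4$ and $d(a,a')<2$. The vertices with $d(a,b)>3$ contribute at most $e^{-3}<0.05$ to this integral. For any other $b$, the triangle $a,a',b$ has perimeter less than $10$, so $[a,a']\subseteq[a,b]\cup[a',b]$. Hence $\Phi(a,\nu)+\Phi(a',\nu)\ge1/3$ at every point of $[a,a']$. Now take $L^2$ norms.
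\end{proof}

\section{Construction of an invariant limit on the tangent bundle}\label{sec:limit}

\subsection{Statement of result}
This section and the next prove the following qualitative form of Theorem \ref{thm:girth}.

\begin{prop}\label{prop:main}
For an expanding action, there is no sequence of measurable maps $f_n:M\to H_n$ to metric graphs such that
\begin{enumerate}[(1)]
\item the girth of $H_n$ tends to infinity,
\item $d(f_n(sx),f_n(x))\to0$ in measure on $M$ for each $s\in S$, and
\item $d(f_n(x),f_n(y))\to\infty$ in measure on $M\times M$.
\end{enumerate}
\end{prop}

Suppose that such a sequence exists.

\subsection{Coordinates and choice of scale}
Let $m=\dim M$. Cover $M$, up to a closed null set, by finitely many disjoint bi-Lipschitz charts. This identifies $M$ with a bounded open set $\Omega\subset\R^m$ of volume $1$. Since $\mu$ is comparable to Lebesgue measure, we may use Lebesgue measure from now on, at the cost of changing $C_0$ and $J$. Each $s\in S$ is an open, locally bi-Lipschitz injection, with uniform constants, on an open subset of $\Omega$ of full measure. By Rademacher's theorem it has a derivative $Ds(x)$ almost everywhere, and $Ds(x)^{\pm1}$ is uniformly bounded. Outside $\Omega$, extend $s$ by the identity and $f_n$ by a constant.

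Let $A_n(r)$ be the mean of $e^{-d(f_n(x),f_n(x+rv))}$ over $x\in\Omega$ and $|v|<1$. Translation is continuous in measure, so $A_n$ is continuous on $[0,\infty)$, and $A_n(0)=1$. For fixed $r>0$, condition (3) bounds $\limsup_nA_n(r)$ by the volume of the set of points of $\Omega$ within distance $r$ of its complement. This volume tends to $0$ with $r$. So for large $n$ there are $r_n>0$ with $r_n\to0$ and $A_n(r_n)=0.9$. Define
\[
\kappa_n(x,v)=e^{-d(f_n(x),f_n(x+r_nv))}.
\]
Pass to a subsequence along which $\kappa_n$ converges to a function $\kappa$ in the weak-$*$ topology of $L^\infty(\R^m\times\R^m)$. Then $0\le\kappa\le1$, and
\begin{equation}\label{eq:normal}
\text{the mean of $\kappa$ over $\Omega\times\{|v|<1\}$ is $0.9$.}
\end{equation}

\subsection{Local averages}
For real $\phi\in L^1(\Omega\times\R^m)$ write $\phi_x=\phi(x,\cdot)$, and put $\phi_x=0$ for $x\notin\Omega$. Let $\nu_n^\phi(x)$ be the image of the measure $\phi_x(v)\,dv$ under $v\mapsto f_n(x+r_nv)$. Set
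\[
W_n^\phi(x)=W\big(f_n(x),\nu^\phi_n(x)\big)=\int w\big(f_n(x),f_n(x+r_nv)\big)\,\phi_x(v)\,dv .
\]
Each $s\in S$ gives a bounded invertible operator on $L^1(\Omega\times\R^m)$ by the formula
\[
(s^*\phi)_x(v)=\phi_{sx}(Ds(x)v)\,|\det Ds(x)| .
\]

\begin{lem}\label{lem:transfer}
For all $\phi$ and $s\in S$, we have $\int_\Omega\|W_n^\phi(sx)-W_n^{s^*\phi}(x)\|\,dx\to0$.
\end{lem}

\begin{proof}
Since $\|W_n^\phi(x)\|\le\|\phi_x\|_1$, we may assume that $\phi$ is continuous with compact support. The integrand is then bounded, so it suffices to prove convergence in measure.

Let $x$ be a point of differentiability of $s$ that is also a Lebesgue point of $|\det Ds|$. Put $s_n(v)=(s(x+r_nv)-sx)/r_n$. Since $s^{-1}$ is Lipschitz near $sx$, there is a ball $B$, independent of $x$, such that $s_n(B)$ contains the support of $\phi_{sx}$ for large $n$. The change of variables formula gives
\[
W_n^\phi(sx)=\int_Bw\big(f_n(sx),f_n(s(x+r_nv))\big)\,\phi_{sx}(s_n(v))\,|\det Ds(x+r_nv)|\,dv .
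\]
By the choice of $x$, the scalar weight in this integral converges in $L^1(B)$ to $(s^*\phi)_x$, which is uniformly bounded and supported in $B$. It remains to see that
\[
w\big(f_n(sx),f_n(s(x+r_nv))\big)-w\big(f_n(x),f_n(x+r_nv)\big)
\]
tends to zero in norm, in measure on $\Omega\times B$. This follows from Lemma \ref{lem:w}(a) and conditions (1) and (2), with (2) applied at $x$ and at $x+r_nv$.
\end{proof}

\begin{lem}\label{lem:quadratic}
For every $\Theta\in L^1(\Omega\times\R^m\times\R^m)$,
\[
\int\Theta(x,v,v')\,e^{-d(f_n(x+r_nv),f_n(x+r_nv'))}\longrightarrow\int\Theta(x,v,v')\,\kappa(x,v-v').
\]
\end{lem}

\begin{proof}
Extend $\Theta$ by zero and substitute $y=x+r_nv'$. The left side becomes $\int\Theta(y-r_nv',v,v')\,\kappa_n(y,v-v')$. The first factor converges to $\Theta$ in $L^1$. This is clear if $\Theta$ is continuous with compact support, and it follows in general by density. Now use the weak-$*$ convergence of $\kappa_n$.
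\end{proof}

\subsection{Properties of the limit}

\begin{lem}\label{lem:kappa}
For almost every $x\in\Omega$, the function $\kappa(x,\cdot)$ agrees almost everywhere with a continuous, even, positive definite function $\kappa_x$. For almost every $x$,
\begin{equation}\label{eq:invariant}
\kappa_{sx}(Ds(x)v)=\kappa_x(v)\qquad\text{for all $s\in S$ and $v\in\R^m$.}
\end{equation}
The value $\kappa_x(0)$ is almost everywhere equal to a constant $c\ge0.9$.
\end{lem}

\begin{proof}
Exchanging $v$ and $v'$ in Lemma \ref{lem:quadratic} shows that $\kappa$ is even in $v$. Next take $\Theta=\one_E(x)\psi(v)\psi(v')$, with $E\subseteq\Omega$ measurable and $\psi\in L^1(\R^m)$ real. By Lemma \ref{lem:positive} and condition (1), the limit is nonnegative. Let $\psi$ run over a countable dense set. We conclude that for almost every $x$,
\[
\iint\kappa(x,v-v')\psi(v)\psi(v')\,dv\,dv'\ge0\qquad\text{for all real $\psi\in L^1(\R^m)$.}
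\]
So $\kappa(x,\cdot)$ is a bounded function of positive type. Every such function agrees almost everywhere with a continuous positive definite function \cite[\S3.3]{Fol}. The function $\kappa_x(v)$ is jointly measurable, since it is a limit of averages of $\kappa(x,\cdot)$ over small balls.

The first coordinate of $W_n^\phi(x)$ is $\int\kappa_n(x,v)\phi_x(v)\,dv$. Take first coordinates in Lemma \ref{lem:transfer}, integrate over $x$, and pass to the weak-$*$ limit. In the first term we change variables to $sx$ before taking the limit, and change back afterwards. The result is
\[
\iint\kappa_{sx}(Ds(x)v)\,(s^*\phi)_x(v)\,dv\,dx=\iint\kappa_x(v)\,(s^*\phi)_x(v)\,dv\,dx .
\]
Since $s^*$ is onto, \eqref{eq:invariant} follows. In particular $\kappa_x(0)$ is invariant, hence constant. As $\kappa_x\le\kappa_x(0)$, the bound $c\ge0.9$ follows from \eqref{eq:normal}.
\end{proof}

\section{Construction of almost invariant averages}\label{sec:averages}

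\subsection{Construction of the neighborhoods}
There may be no nonzero $\phi\ge0$ with $s^*\phi=\phi$ for all $s$. This happens for $\SL(2,\Z)$ acting on the torus. However, we need invariance only in the directions that $\kappa$ detects.

\begin{constr}\label{constr:phi}
By Bochner's theorem, $\kappa_x(v)=\int\cos\langle\xi,v\rangle\,d\widehat\kappa_x(\xi)$ for a finite positive measure $\widehat\kappa_x$. Let $V_x$ be the subspace orthogonal to the support of $\widehat\kappa_x$. Then $\kappa_x$ is invariant under translation by $V_x$, and
\[
V_x=\{v:\kappa_x(\tau v)=c\text{ for all }\tau\ge0\}.
\]
The subspace $V_x$ depends measurably on $x$. Indeed, it is the kernel of the quadratic form $\int\langle\xi,v\rangle^2e^{-|\xi|^2}d\widehat\kappa_x(\xi)$, whose coefficients are integrals of $\kappa_x$ against fixed Schwartz functions.

For an integer $j\ge10$, put
\[
U_x^j=\{v:\kappa_x(\tau v)>c-1/j\text{ for all }\tau\in[0,1]\}.
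\]
This is an open $V_x$-invariant neighborhood of $0$. For large $j$ its image in $\R^m/V_x$ is bounded. To see this, consider the set of unit vectors $\theta\perp V_x$ such that $\kappa_x(\tau\theta)<c-1/j$ for some $\tau\in[0,j]$. These sets are open, increase with $j$, and cover the unit sphere of $V_x^\perp$. By compactness one of them is the whole sphere.

Let $U_x=U_x^j$ for the least $j\ge10$ for which the image is bounded. Boundedness can be tested on rational vectors, so this $j$ is measurable in $x$. Let $\phi_x$ be the uniform probability density on
\[
(U_x\cap V_x^\perp)+\{v\in V_x:|v|<1\}.
\]
\end{constr}

From now on $\phi$ denotes this function. Write $\nu_n=\nu_n^\phi$ and $W_n^\phi=(\alpha_n,\Phi_n)$.

\begin{lem}\label{lem:almostinv}
For each $s\in S$, we have $\int_\Omega\|W^\phi_n(sx)-W^\phi_n(x)\|\,dx\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:invariant}, the map $Ds(x)$ takes $V_x$ to $V_{sx}$ and $U_x^j$ to $U_{sx}^j$ for every $j$. So it takes $U_x$ to $U_{sx}$. Hence the measures with densities $\phi_x$ and $(s^*\phi)_x$ have the same image in $\R^m/V_x$, namely the uniform probability measure on $U_x/V_x$.

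Put $\psi=\phi-s^*\phi$. Since $\kappa_x$ is $V_x$-invariant, $\int\kappa_x(v-v')\psi_x(v)\,dv=0$ for every $v'$. Lemma \ref{lem:quadratic} with $\Theta=\psi_x(v)\psi_x(v')$ therefore gives $\int Q(\nu_n^\psi(x))\,dx\to0$. As $\|\nu^\psi_n(x)\|\le2$, Lemma \ref{lem:positive} yields $\int\|W_n^\psi(x)\|^2dx\to0$. Now $W_n^\psi=W_n^\phi-W_n^{s^*\phi}$, so Lemma \ref{lem:transfer} finishes the proof.
\end{proof}

\begin{lem}\label{lem:vanish}
In measure on $\Omega$, the functions $\alpha_n$ converge to a constant that is at least $0.8$, and $\|\Phi_n\|\to0$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:almostinv} and \ref{lem:basic}(a), we have $\Var(W_n^\phi)\to0$. Also $\int\alpha_n\to\iint\kappa\phi\ge c-0.1\ge0.8$. This proves the first claim. For the second, write
\[
\|\Phi_n(x)\|^2+\|\Phi_n(y)\|^2=\|\Phi_n(x)-\Phi_n(y)\|^2+2\langle\Phi_n(x),\Phi_n(y)\rangle .
\]
The first term on the right tends to $0$ in measure on $\Omega\times\Omega$. So does the second, by Lemma \ref{lem:w}(b) and condition (3).
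\end{proof}

\subsection{End of the proof of Proposition \ref{prop:main}}
Let $G$ be the set of $(x,v)\in\Omega\times\R^m$ with $\|\phi_x-\phi_x(\cdot-v)\|_1<0.05$. For almost every $x$, the fiber of $G$ over $x$ is an open neighborhood of $0$.

Fix $v$ and write $y=x+r_nv$. The measure $\nu_n(y)$ is the image of $\phi_y(v'-v)\,dv'$ under $v'\mapsto f_n(x+r_nv')$. Therefore
\[
\|\nu_n(x)-\nu_n(y)\|\le\|\phi_x-\phi_x(\cdot-v)\|_1+\|\phi_x-\phi_{y}\|_1 .
\]
The last term tends to $0$ in $L^1(dx)$, by continuity of translation. Let $\nu$ be the minimum of the measures $\nu_n(x)$ and $\nu_n(y)$. By Lemma \ref{lem:vanish}, we have
\[
\alpha(f_n(x),\nu)\ge0.7\qquad\text{and}\qquad\alpha(f_n(y),\nu)\ge0.7
\]
for all $x$ with $(x,v)\in G$, outside a set whose measure tends to $0$. The function $\Phi(a,\nu)$ is nonnegative and increases with $\nu$. So for these $x$, Lemma \ref{lem:center} gives
\[
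d(f_n(x),f_n(y))\le9\big(\|\Phi_n(x)\|+\|\Phi_n(y)\|\big)^2 ,
\]
and the right side tends to $0$ in measure.

This holds for every $v$, so $\kappa=1$ almost everywhere on $G$. Hence, for almost every $x$, the function $\kappa_x$ equals $1$ near the origin. Then $\widehat\kappa_x$ is the unit mass at $0$, and $\kappa_x\equiv1$. This contradicts \eqref{eq:normal}. \qed

\subsection{Proof of Theorem \ref{thm:girth}}
Suppose that (i) fails. Then there are maps $f_n:M\to(H_n,\rho_n)$, where $\rho_n=\min\{d_{H_n},R_n\}$, with $\Var(f_n)>n\,\E(f_n)$. Rescale lengths so that $\Var(f_n)=\sqrt n$. Then $R_n\ge\sqrt n$ and $\E(f_n)\to0$, which gives conditions (1) and (2) of Proposition \ref{prop:main}. By Lemma \ref{lem:basic}(b), $\sup_a\mu\{\rho_n(f_n,a)\le r\}\to0$ for every $r$. This gives condition (3), a contradiction.

For (ii), put $\rho=\min\{d_H,R\}$ and $g=R/4$, and call a cycle \emph{short} if its length is at most $g$. A connected subgraph of $H$ with at most $R$ edges contains at most one cycle. In particular, distinct short cycles are more than $2g$ apart.

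Let $\pi:H\to H'$ collapse each short cycle to a vertex. Then $H'$ has no cycle of length at most $g$. Indeed, such a cycle would have to pass through a collapsed vertex. An arc of it between consecutive visits to collapsed vertices would lift to $H$. With the short cycles at its ends, the lift would form a connected subgraph with at most $3g$ edges and two cycles.

Apply (i) to $\pi\circ f$, with truncation at $g$. We get a vertex $a$ of $H$ with
\[
\int\min\{d_{H'}(\pi f,\pi a),g\}\lesssim\E(f).
\]
A geodesic of $H'$ of length less than $g$ meets at most one collapsed vertex. So $d_{H'}(\pi b,\pi a)<g$ implies $d_H(b,a)\le2g$. Hence the set $\{d_H(f,a)>2g\}$ has measure $\lesssim\E(f)/g$. Redefine $f$ to be $a$ on this set, and call the new map $f'$. Then $\int\rho(f,f')\lesssim\E(f)$, and so $\E(f')\lesssim\E(f)$.

The map $f'$ takes values in the ball $B(a,2g)$. There $\rho$ agrees with the path metric of the subgraph spanned by $B(a,R)$. A connected graph with at most one cycle embeds isometrically in $L^1$. So Lemma \ref{lem:basic}(a) gives $\Var(f')\le C_0\E(f')$, and therefore $\Var(f)\lesssim\E(f)$. \qed

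\section{Rigidity of maps of small energy}\label{sec:rigid}

\subsection{Local geometry of level sets}
Assume the setting of Theorem \ref{thm:rigid}, and write $\rho=\rho_t$ and $g=g_t$. Note that $g\le3t$, and that right translations of $L$ preserve $\rho$.

If $\rho(y,y')<g/2$, there is a unique way to write
\begin{equation}\label{eq:split}
y'=\lambda yh\qquad\text{with $\lambda\in\Lambda$, $h\in L$ and }|\lambda|+t\|h-1\|<g/2 .
\end{equation}
Indeed, $\|h-1\|=\|\lambda y-y'\|$, and two different choices of $\lambda$ would contradict the definition of $g$. We denote these elements by $\lambda(y,y')$ and $h(y,y')$. They satisfy $\rho(y,y')=|\lambda|+t\|h-1\|$. In particular,
\begin{equation}\label{eq:right}
\rho(yh,yh')=t\|h-h'\|\qquad\text{whenever }t\|h-h'\|<g/2 .
\end{equation}

\begin{lem}\label{lem:gap}
There is a constant $A$, independent of $t$, with the following property. Let $\sigma>0$, and assume that $D=2A\sigma$ is at most $g/100$. Let $f_1,f_2:K\to L_t$ have energy at most $\sigma$, with $\Var(f_1)>17D$ and $\int\rho(f_1,f_2)\le D$. Then some $h_0\in L$ satisfies
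\[
t\|h_0-1\|\le2D\qquad\text{and}\qquad\int\rho(f_1h_0,f_2)\le D/2 .
\]
\end{lem}

\begin{proof}
We take $A\ge C_0$. The implied constants below do not depend on $A$.

For $z\in L$, let $\beta_z\in L^1(L)$ be the probability density proportional to $(D-t\|\cdot-z\|)_+$. Haar measure is doubling, so $\|\beta_z-\beta_{z'}\|_1\lesssim t\|z-z'\|/D$. Let $\Lambda$ carry the Cayley tree in which edges come from left multiplication by generators. Right multiplications are isometries of this tree. For $\rho(y,y')\le3D$, with $\lambda$ and $h$ as in \eqref{eq:split}, define
\[
I_1(y,y')=t(h-1),\qquad
I_2(y,y')=\frac12\sum_{\{\omega,\omega'\}}\big(\beta_{\omega y}+\beta_{\omega'y}\big),
\]
where the sum runs over the edges of the geodesic $[1,\lambda]$. We regard the space of matrices as an $L^1$-space by using real coordinates. We have $\|I_1\|\lesssim D$ and $\|I_2\|=|\lambda|\le3D$. The support of $I_2(y,y')$ lies within $\rho$-distance $4D$ of $y$, so $I_2$ is local.

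We check that both maps are $O(1)$-Lipschitz. By the bounds on their norms, it suffices to compare $(y,y')$ with a pair $(\tilde y,\tilde y')$ at distance $\eps\le D$. Write $\tilde y=\tau y\eta$ and $\tilde y'=\tau'y'\eta'$ as in \eqref{eq:split}. By uniqueness,
\[
\lambda(\tilde y,\tilde y')=\tau'\lambda\tau^{-1},\qquad h(\tilde y,\tilde y')=\eta^{-1}h\eta'.
\]
So $I_1$ changes by $O(\eps)$. The function $I_2(\tilde y,\tilde y')$ is the sum above, taken over the edges of $[\tau,\tau'\lambda]$ and with $y\eta$ in place of $y$. This geodesic differs from $[1,\lambda]$ in at most $|\tau|+|\tau'|\le\eps$ edges. There are at most $3D$ common edges, and the term of each changes by $O(\eps/D)$. So $I_2$ also changes by $O(\eps)$.

Put $u=\rho(f_1,f_2)$ and $G=\{u\le2D\}$. Then $\mu(G)\ge1/2$. Outside $G$ we have $u\le2(u-\int u)$, so Lemma \ref{lem:cutoff} gives $\int_{K\setminus G}u\lesssim\sigma$. On $G$, write $f_2(x)=\lambda(x)f_1(x)h(x)$ as in \eqref{eq:split}. Applied to $I_2$ and to $I_1$, Lemma \ref{lem:cutoff} gives
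\[
\int_G|\lambda(x)|\lesssim\sigma,\qquad\iint_{G\times G}t\|h(x)-h(x')\|\lesssim\sigma .
\]
Choose $x_0\in G$ such that $h_0=h(x_0)$ satisfies $\int_Gt\|h(x)-h_0\|\lesssim\sigma$. Then $t\|h_0-1\|\le2D$. On $G$ we have $\rho(f_1h_0,f_2)\le|\lambda(x)|+t\|h(x)-h_0\|$. Outside $G$ we have $\rho(f_1h_0,f_2)\le u+2D\le2u$. Thus $\int\rho(f_1h_0,f_2)\lesssim\sigma$, and we take $A$ larger than the implied constant.
\end{proof}

\subsection{Construction of a homomorphism}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\sigma=\E(f)$ and $D=2A\sigma$. If $C$ is large, then $D\le g/100$, and $D/t\le6A/C$ is as small as we wish. If $\sigma=0$ or $\Var(f)\le17D$, a constant map $f_0$ will do. Assume that neither holds. For $(k,h)\in K\times L$ put
\[
\Psi(k,h)=\int\rho\big(f(xk),f(x)h\big)\,d\mu(x).
\]
The function $\Psi$ is continuous and vanishes at the identity. Since $\mu$ and $\rho$ are right invariant, $\Psi$ is subadditive on $K\times L$ and invariant under inversion. Let $\mathcal A=\{\Psi\le D/2\}$. This set has two properties.

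First, let $(k,h)$ and $(k,h')$ lie in $\mathcal A$. Then $\int\rho(fh,fh')\le D$. By \eqref{eq:right}, either $t\|h-h'\|\le D$ or $t\|h-h'\|\ge50D$. In the first case we call the two elements \emph{equivalent}. This is an equivalence relation.

Second, let $(k,h)$ and $(k',h')$ lie in $\mathcal A$. Then $\Psi(kk',hh')\le D$. Apply Lemma \ref{lem:gap} to $f_1=fhh'$ and $f_2=f(\,\cdot\,kk')$, which have the same energy and variation as $f$. We obtain $h''$ with
\[
(kk',h'')\in\mathcal A\qquad\text{and}\qquad t\|h''-hh'\|\le2D .
\]

Define the product of the classes of $(k,h)$ and $(k',h')$ to be the class of $(kk',h'')$. Other choices change $h''$ by at most $6D/t$, so the product is well defined. The two bracketings of a triple product differ by at most $8D/t$, so it is associative. The class of $(1,1)$ is an identity, and $(k^{-1},h^{-1})$ represents an inverse of $(k,h)$. Thus the classes form a group $\mathcal G$, which comes with a homomorphism to $K$.

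Let $O$ be a connected open neighborhood of $1$ in $K$ with $O\times\{1\}\subseteq\mathcal A$. The map sending $k\in O$ to the class of $(k,1)$ is a local homomorphism. A local homomorphism from a connected neighborhood of the identity in a simply connected group extends to the whole group \cite[Ch.~II, \S VII]{Che}. The extension $K\to\mathcal G$ is a section of $\mathcal G\to K$, because $O$ generates $K$. Choosing representatives, we get a map $\delta_0:K\to L$ with
\[
\delta_0|_O=1,\qquad\Psi(k,\delta_0(k))\le D/2,\qquad t\|\delta_0(kk')-\delta_0(k)\delta_0(k')\|\le3D .
\]

Cover $K$ by finitely many translates $k_iO$. On $k_iO$, the map $\delta_0$ is within $3D/t$ of $\delta_0(k_i)$. Average the matrices $\delta_0(k_i)$ with a partition of unity and take the unitary part of the result. This gives a continuous map $K\to\mathrm U(\ell)$ within $O(D/t)$ of $\delta_0$. We now use Kazhdan's theorem \cite{Kaz}: for small $\eps$, a continuous map from a compact group to a unitary group that is multiplicative up to $\eps$ in operator norm lies within $O(\eps)$ of a continuous representation. So there is a continuous homomorphism $\delta$ with $t\|\delta-\delta_0\|\lesssim\sigma$. It takes values in $\SU(\ell)$, because $K$ is perfect.

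We have shown that $\Psi(k,\delta(k))\lesssim\sigma$ for all $k$. Average over $k$ and use Fubini's theorem. For some $x_0$,
\[
\int\rho\big(f(x),f(x_0)\delta(x_0^{-1}x)\big)\,d\mu(x)\lesssim\sigma .
\]
With $y=f(x_0)\delta(x_0)^{-1}$, the second map is $x\mapsto(y\delta(x)y^{-1})y$, which is affine.
\end{proof}

\section{Families of expanders}\label{sec:families}

\subsection{Reduction to the action}

\begin{lem}\label{lem:discrete}
Let $\{X_n\}$ be a geometric expander. Suppose that $\Var_p(f)\le B\,\E_p(f)$ for all measurable $f:M\to Y$ with finitely many values. Then $\gamma(X_n,\rho^p)\le(CB)^p$, where $C$ depends only on $\{X_n\}$ and $S$.
\end{lem}

\begin{proof}
Write $X_n=(V,E)$. Choose $P$ that bounds the degrees and such that all cells have volume between $1/(P|V|)$ and $P/|V|$. View $F:V\to Y$ as a map $f$ on $M$ that is constant on cells. The mean of $\rho(F(u),F(v))^p$ over all pairs is at most $P^2\Var_p(f)^p$. Since $|E|\le P|V|/2$, each $s\in S$ satisfies
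\[
\int\rho(f(sx),f(x))^p\,d\mu\le\frac{2P}{|V|}\sum_{E}\rho(F(u),F(v))^p\le\frac{P^2}{|E|}\sum_{E}\rho(F(u),F(v))^p .
\]
So $\gamma(X_n,\rho^p)\le P^4(|S|B)^p$.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Put $R=\lfloor\frac15\log_{\Delta-1}N\rfloor$. With probability tending to $1$, the graph $H$ is connected with diameter at most $2\log_{\Delta-1}N$ \cite{BV}, and each ball of radius $R$ spans at most one cycle \cite[Lemma 2.1]{LS}. For large $N$ we then have $d_H\le11\min\{d_H,R\}$. So Theorem \ref{thm:girth}(ii) gives $\Var(f)\lesssim\E(f)$ for maps to $(H,d_H)$. By Lemma \ref{lem:basic}(c), $\Var_p(f)\lesssim p\,\E_p(f)$. Now apply Lemma \ref{lem:discrete}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cat0}]
Let $Z$ be such a complex, let $f:M\to Z$ take finitely many values, and let $z$ be its barycenter. The tangent cone $T_z$ is the Euclidean cone over the link of $z$, a finite graph with no cycle shorter than $2\pi$ \cite[Ch.~II.5]{BH}. The map $\log_z:Z\to T_z$ is $1$-Lipschitz, preserves distances from $z$, and takes the distribution of $f$ to a measure whose barycenter is the apex \cite{IN}. So $\E_2(\log_zf)\le\E_2(f)$ and
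\[
\Var_2(f)\le2\|d(f,z)\|_2\le2\Var_2(\log_zf).
\]

Write $\log_zf=(r,\theta)$ in polar coordinates, with $\theta$ a fixed direction where $r=0$. Let $\bar r=\int r$. By Lemma \ref{lem:basic}(a) and (c), we have $\|r-\bar r\|_2\lesssim\E_2(f)$. So replacing $r$ by $\bar r$ changes $\Var_2$ and $\E_2$ by $O(\E_2(f))$. On the sphere of radius $\bar r$, the cone metric is comparable to $\bar r\min\{d,2\pi\}$, where $d$ is the metric of the link. If the link is disconnected, join its components by long edges without creating cycles. Theorem \ref{thm:girth}(i) and Lemma \ref{lem:basic}(c), applied to $\theta$ after subdividing edges, give $\Var_2(f)\lesssim\E_2(f)$. Now apply Lemma \ref{lem:discrete}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mutual}]
Put $K=\SU(k)$. Both translation actions have a spectral gap, by Bourgain and Gamburd \cite{BG}. The graph metric of $X_t(\Lambda)$ is uniformly bi-Lipschitz to the restriction of $\rho_t$ to the defining net \cite[\S6]{Vig}.

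Suppose that (a) holds, with homomorphism $\delta$. Map each vertex $x$ of $X_t(\Gamma)$ to a net point nearest to $\delta(x)$. Adjacent vertices go to points at bounded distance. On the other hand, $\rho_t(\delta(x),\delta(x'))\to\infty$ unless $\delta(x'x^{-1})\in\Lambda$, and the exceptional pairs form a null set. So the mean distance tends to infinity, and (b) fails.

For the converse we use Liouville's inequality. In a fixed number field, a nonzero number whose denominator and conjugates are at most $e^{n}$ in modulus has modulus at least $e^{-O(n)}$. Applied to the entries of $\lambda-1$, this gives $\|\lambda-1\|\ge e^{-O(|\lambda|)}$ for $\lambda\ne1$. So $g_t\gtrsim1+\log t$. A unit ball in $L_t$ has measure $\gtrsim t^{-\dim L}$. By \eqref{eq:expand} for $\Lambda$, increasing the radius by $1$ multiplies the measure by a definite factor, until it exceeds $1/2$. Therefore
\[
\diam L_t\lesssim1+\log t\lesssim g_t .
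\]

Suppose that (b) fails. By Lemmas \ref{lem:discrete} and \ref{lem:basic}(c), there are maps $f_n:K\to L_{t_n}$ whose energies $\sigma_n$ satisfy $\Var(f_n)>n\sigma_n$. In particular $\sigma_n=o(1+\log t_n)$. For large $n$, Theorem \ref{thm:rigid} gives an affine map $x\mapsto\delta_n(x)y_n$ at mean distance $O(\sigma_n)$ from $f_n$. The homomorphism $\delta_n$ is nontrivial, since otherwise $\Var(f_n)\lesssim\sigma_n$. The energy of the affine map is $\sum_s\rho_{t_n}(1,\delta_n(s))$, and it is $O(\sigma_n)$. So there are $\lambda_s\in\Lambda$, depending on $n$, with
\[
|\lambda_s|+t_n\|\lambda_s-\delta_n(s)\|\lesssim\sigma_n\qquad(s\in S).
\]

Two tuples in $\mathrm U(\ell)$ are simultaneously conjugate if they give the same trace to every word of length at most $b$ in the matrices and their inverses, where $b$ depends only on $\ell$ \cite{Pro}. For such a word $\omega$, consider
\[
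\zeta=\tr\omega\big((\lambda_s)_s\big)-\tr\omega\big((\delta_n(s))_s\big).
\]
The group $K$ has finitely many characters of degree $\ell$, and each is an integer polynomial in the matrix entries. So $\zeta$ lies in a fixed number field, and its denominator and conjugates are at most $e^{O(1+\sigma_n)}$. Also $|\zeta|\lesssim\sigma_n/t_n$. Since $\sigma_n=o(1+\log t_n)$, Liouville's inequality forces $\zeta=0$ for large $n$. Hence a conjugate of $\delta_n$ takes each $s$ to $\lambda_s$, and (a) holds.

Finally, let $q\equiv1\pmod4$ be prime. The group $\Gamma_q<\SU(2)$ is generated by the quaternions $(a_0+a_1\mathbf i+a_2\mathbf j+a_3\mathbf k)/\sqrt q$, where the $a_i$ are integers, $\sum a_i^2=q$, and $a_0$ is odd and positive. It is free of rank $(q+1)/2$ \cite{LPS}, and hence dense. Its traces lie in $\Z[1/\sqrt q]$. The squared trace $4a_0^2/q$ of a generator does not lie in $\Z[1/\sqrt{q'}]$ for any other prime $q'$. Every nontrivial continuous endomorphism of $\SU(2)$ is inner, so (a) fails for the pair $\Gamma_q,\Gamma_{q'}$.
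\end{proof}

\end{document}
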